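\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\bone}{\beta_1^{(2)}}
\newcommand{\cH}{\check H}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
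\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}

\title{A Boundary Criterion for Fixed Price}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which torsion-free, locally quasiconvex, cubulated hyperbolic
groups have fixed price. They are exactly the groups whose boundary has
conformal dimension at most one, that is, those assembled from the trivial
group by splittings over cyclic subgroups. For all the others, the Bernoulli
shift has cost strictly greater than $1+\bone$. In particular, a generic
one-relator group on at least three generators does not have fixed price.
\end{abstract}

\maketitle

\section{Introduction}

The cost of a free probability-measure-preserving (pmp) action of a countable
group $\Gamma$ is the infimal number of edges per point needed to connect its
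orbits measurably. Its infimum over all free actions is $\cost(\Gamma)$, and
$\Gamma$ has \emph{fixed price} when the choice of action makes no
difference. Gaboriau \cite{GaboriauCost,GaboriauL2} proved that
$\cost(\Gamma)\ge1+\bone(\Gamma)$ for infinite $\Gamma$, and established fixed
price for free groups, surface groups, and their amalgams over amenable
subgroups. By Ab\'ert and Weiss \cite{AbertWeiss}, the most expensive free
action of a finitely generated group is the Bernoulli shift on $[0,1]^\Gamma$.

Fixed price one is now well established in higher rank, through the work of
Fr\k{a}czyk--Mellick--Wilkens \cite{FMW} and Khezeli \cite{Khezeli} and the
product-neighbourhood criterion of Slutsky \cite{Slutsky}. On the other hand,
a group without fixed price was recently constructed in \cite{OpenAI}, as an
amalgam of a free group of rank $100$ with a direct product. The problem
therefore becomes to decide which groups have fixed price. One-relator groups
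and few-relator random groups are natural test cases. Their costs were studied
by Poulin--Wr\'obel \cite{PoulinWrobel} and Donoso-Echenique--Silva
\cite{DonosoSilva}. The former compute the cost of every infinite one-relator
group, and explain why their method does not reach the Bernoulli shift.

We answer the question for a large class of hyperbolic groups. Within this
class, Gaboriau's original examples turn out to be the only ones.

A hyperbolic group is \emph{locally quasiconvex} if all its finitely generated
subgroups are quasiconvex. We call it \emph{rigid} if its boundary is nonempty
and connected and has no local cut points. The kernel of a free-by-cyclic group
is allowed to have infinite rank.

\begin{theorem}\label{thm:criterion}
Let $\Gamma$ be a locally quasiconvex hyperbolic group which is virtually
free-by-cyclic. If some finitely generated subgroup of $\Gamma$ is rigid, then
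\[
 \cost\bigl(\Gamma\curvearrowright[0,1]^\Gamma\bigr)>\cost(\Gamma)=1+\bone(\Gamma).
\]
In particular, $\Gamma$ does not have fixed price.
\end{theorem}

For torsion-free groups this is the only obstruction.

\begin{theorem}\label{thm:classification}
Let $\Gamma$ be a nontrivial, torsion-free, locally quasiconvex hyperbolic
group which is virtually free-by-cyclic. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ has fixed price.
\item No finitely generated subgroup of $\Gamma$ is rigid.
\item $\Gamma$ is obtained from trivial groups by finitely many amalgams and
HNN extensions over trivial or infinite cyclic subgroups.
\item The conformal dimension of $\partial\Gamma$ is at most one.
\end{enumerate}
\end{theorem}

Thus fixed price is a quasi-isometry invariant among these groups. The new
implication is (1)$\Rightarrow$(2). The rest follows from
\cite{GaboriauCost,CarrascoMackay,Mackay}.

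\begin{corollary}\label{cor:classes}
Let $\Gamma$ be a locally quasiconvex hyperbolic group acting geometrically on
a CAT(0) cube complex, or a finitely generated one-relator group whose relator
has primitivity rank different from two. If $\Cdim\partial\Gamma>1$, then
$\Gamma$ does not have fixed price. The converse holds when $\Gamma$ is
torsion-free.
\end{corollary}

This includes all one-relator groups with torsion or with negative immersions,
and it shows that failure of fixed price is typical.

\begin{corollary}\label{cor:generic}
Let $m\ge3$, and let $w$ be a uniformly random cyclically reduced word of
length $n$. With probability tending to one as $n\to\infty$, the group
$\langle a_1,\dots,a_m\mid w\rangle$ has cost $m-1$, while its Bernoulli shift
has cost strictly greater than $m-1$.
\end{corollary}

Our argument gives no explicit size for the gap. It does not cover groups that
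fail to be locally quasiconvex, such as one-relator groups of primitivity rank
two.

The proof is a connectedness argument. From a graphing of the Bernoulli shift
with cost close to $1+\bone$ we build a continuous path of random
$2$-complexes mapping to the Cayley complex. The path starts at the empty
complex, ends at one that detects all of $\cH^1(\partial\Gamma)$, and carries
almost no first $\ell^2$-cohomology beyond that of $\Gamma$. In the limit,
every function of finite energy on such a complex is approximated by functions
on $\Gamma$. Taking winding numbers, we deduce a dichotomy: either a class that
is nonzero on the rigid subgroup dies on the complex, or the rigid subgroup
singles out a component. Both alternatives are open, which is a contradiction.

The key probabilistic input is Fr\k{a}czyk's theorem \cite{Fraczyk} that sparse
factors of iid are approximately hyperfinite, which was proved with
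applications to cost in mind. We also use Stallings folds \cite{Stallings},
the presentations of Feighn and Handel \cite{FeighnHandel}, and the algebra of
finite-energy boundary functions studied by Bourdon and Kleiner
\cite{BourdonKleiner}. Lemma~\ref{lem:round} is a measured form of the negative
immersions theorem of Abdenbi and Wise \cite{AbdenbiWise}.

\section{Sparse sets in hyperbolic groups}

Throughout this section, $G$ is a non-elementary hyperbolic group. We choose
generators so that the flag complex of the Cayley graph is a contractible Rips
complex. Constants $O(1)$ depend only on $G$. For $Q\subseteq G$ we write
$\partial Q\subseteq\partial G$ for its limit set, and $\hull(\Sigma)$ denotes
the union of the geodesics joining points of $\Sigma\subseteq G\cup\partial G$.

A closed set $T\subseteq\partial G$ with at least two points is
\emph{$\ell$-thick} if every vertex of $\hull(T)$ is within $\ell$ of the
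centre of an ideal triangle with vertices in $T$. A uniformly perfect set is
$\ell$-thick, with $\ell$ depending only on its constant. In particular, one
value of $\ell$ serves for all nondegenerate continua.

An invariant random object is a \emph{weak factor of iid} if its law is a weak
limit of laws of factors of iid. This property passes to measurable factors and
to subgroups. Since Bernoulli shifts of nonamenable groups have spectral gap,
such an object is ergodic under every nonamenable subgroup. The density of an
invariant random set $B$ is $\dens B=\mathbb P(e\in B)$.

\begin{theorem}[{Fr\k{a}czyk \cite[Theorem~1.9]{Fraczyk}}]\label{thm:thin}
For all $\kappa,L>0$ there is $\theta>0$ with the following property. If
$B\subseteq G$ is a weak factor of iid with $\dens B\le\theta$, then there is a
jointly invariant $J\subseteq B$ with $\dens J\le\kappa\dens B$ such that all
$L$-connected components of $B\setminus J$ are finite.
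\end{theorem}

The cited theorem concerns factors of iid on exact groups, which include
hyperbolic groups. It bounds the size of the components uniformly, and so it
passes to weak limits.

\subsection{Clusters}

We begin with a standard count using nested nets; compare \cite{HarPeledMendel}.

\begin{lemma}\label{lem:centres}
If $\Sigma\subseteq G$ is finite, then at most $C_\ell|\Sigma|$ vertices lie
within $\ell$ of the centre of a possibly degenerate triangle with vertices in
$\Sigma$.
\end{lemma}

\begin{proof}
Base Gromov products at $o\in\Sigma$. Every centre is within $O(1)$ of the
centre of a triangle $(o,y,y')$. Put $\Sigma_k=\{o\}$ for $k\le0$. For $k\ge1$,
let $\Sigma_k\supseteq\Sigma_{k-1}$ be a maximal subset of $\Sigma$ whose
distinct points have products less than $k$. Fix a large constant $c$ and put
$j=\lfloor(y|y')\rfloor$.

Unless the centre is within $O(c)$ of $y$ or $y'$, there are
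$z,z'\in\Sigma_{j+c}$ with $(y|z),(y'|z')\ge j+c$. Then $(z|z')=j+O(1)$, so $z$
and $z'$ are distinct and do not both lie in $\Sigma_{j-c}$. One of them, say
$z$, first appears at a step $k(z)\in(j-c,j+c]$. The centre is within $O(c)$ of
the point at distance $k(z)$ along $[o,z]$, and that point depends only on $z$.
\end{proof}

\begin{proposition}\label{prop:clusters}
There is $r=r(G)$ such that, for all $\ell,\theta>0$ and all large $L$, there
is $\eta>0$ with the following property. Every weak factor of iid
$B\subseteq G$ with $\dens B<\eta$ has a factor $\overline B\supseteq B$ such
that:
\begin{enumerate}
\item $\dens\overline B\le\theta$;
\item the $L$-connected components of $\overline B$, called \emph{clusters},
are $r$-quasiconvex;
\item almost surely, the limit set of a cluster contains no $\ell$-thick set.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large constant $r_0$ and let $L\gg r_0$. For any $B\subseteq G$ put
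$B_0=B$. Obtain $B_{n+1}$ from $B_n$ by adding every vertex that lies on a
geodesic of length at most $2L$ between two points of $B_n$, at distance at
least $r_0$ from both. Set $\overline B=\bigcup_nB_n$. If $x$ is added between
$y$ and $z$, and $P$ is a geodesic or a hull, then hyperbolicity gives
\begin{equation}\label{eq:convex}
 d(x,P)\le\max\{O(1),\ d(y,P)-1,\ d(z,P)-1\}.
\end{equation}

To prove (2), join two points of a cluster by a geodesic $P$ and by an
$L$-chain in the cluster. If the point of the chain farthest from $P$ is not
within $O(1)$ of $P$, either delete it or replace it by the midpoint of its two
neighbours. By \eqref{eq:convex}, this process ends with a chain within $O(1)$
of $P$. The geodesics between its consecutive points stay within $r_0$ of the
cluster, so (2) holds with $r=r_0+O(1)$.

We next show that $|\overline\Sigma|\le C_L|\Sigma|$ for finite $\Sigma$. By
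\eqref{eq:convex}, each $x\in\overline\Sigma$ is within $O(1)$ of a geodesic
$[y,z]$ with $y,z\in\Sigma$. Suppose that $x$ is farther than $10L$ from all
centres. Split $\Sigma=\Sigma'\sqcup\Sigma''$ according to the side of $x$ on
which a point projects to $[y,z]$. The two hulls are more than $5L$ from $x$
and from each other. Hence
$\overline\Sigma=\overline{\Sigma'}\cup\overline{\Sigma''}$ misses $x$, which
is absurd. The bound now follows from Lemma~\ref{lem:centres}.

For (1), we may assume that $\theta$ is small and $\eta<\theta$. Each step
multiplies the density by at most a constant $C$. So if
$\dens\overline B>\theta$, then $\theta<\dens B_n\le C\theta$ for some $n$.
Apply Theorem~\ref{thm:thin} to $B_n$ at scale $2L$. A component $P$ of
$B_n\setminus J$ lies in $\overline\Sigma$, where $\Sigma$ consists of
$B\cap P$ and the points of $J$ within $2L$ of $P$. By mass transport,
\[
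 \dens B_n\le C'_L\,(\eta+\kappa\dens B_n).
\]
This is impossible when $\kappa$ and $\eta$ are small.

For (3), let $B'$ be the union of the hulls of all $\ell$-thick sets contained
in limit sets of clusters. It lies within $r+O(1)$ of $\overline B$, so by (1)
its density is as small as we like. Apply Theorem~\ref{thm:thin} to $B'$ at
scale $\ell+O(1)$. Let $x$ lie in a component $P$ of $B'\setminus J$. It is
near the centre of an ideal triangle with sides in $B'$. Following the sides
towards the three ideal vertices until they hit $J$, we see that $x$ is near
the centre of a possibly degenerate triangle whose vertices are points of $J$
close to $P$. Lemma~\ref{lem:centres} gives $\dens B'\le C'_\ell\,\kappa\dens B'$.
Hence $B'$ is empty.
\end{proof}

\subsection{Rigid groups}

Cohomology has real coefficients unless stated otherwise. By Bestvina and Mess
\cite{BestvinaMess}, the connecting map identifies $\cH^1(\partial G)$ with
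$H^2_c$ of the Rips complex, or of any contractible complex on which $G$ acts
geometrically. We use two standard consequences.
\begin{itemize}
\item[(B1)] If a finitely supported $2$-cocycle is supported farther than
$O(1)$ from $\hull(T)$, then its class restricts to zero on the closed set
$T\subseteq\partial G$.
\item[(B2)] A locally finite $2$-cycle pairs to zero with every class that
restricts to zero on the limit set of its support.
\end{itemize}
The first holds because fine cycles in $T$ are filled near $\hull(T)$. The
second is the naturality of the connecting map.

If $G$ is rigid, then $\partial G$ is locally connected \cite{BestvinaMess}.
It is also \emph{annularly linearly connected} \cite{Mackay}: for a fixed
$\lambda$, any two points of an annulus $\{\rho\le d(\xi,\cdot)\le2\rho\}$ are
joined by an arc in $\{\rho/\lambda\le d(\xi,\cdot)\le2\lambda\rho\}$.

\begin{lemma}\label{lem:giant}
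Let $G$ be rigid. There is $\eta_0>0$ such that, for every weak factor of iid
$B$ with $\dens B<\eta_0$, one can equivariantly select a component of the
graph $G\setminus B$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:clusters}. Call a vertex \emph{far} if its distance
from $\overline B$ exceeds a large constant. If $\eta_0$ is small, far vertices
exist almost surely, by ergodicity. We show that they lie in one component.

Suppose that far vertices $x,y$ lie in different components. The coboundary of
the indicator of the component of $x$ is supported on edges meeting $B$. Its
part on the edges meeting a given cluster $Q$ is a cocycle, hence equals
$d\chi_Q$ for some function $\chi_Q$. For some $Q$ we have
$\chi_Q(x)\ne\chi_Q(y)$. This function extends to a locally constant function
on $\partial G\setminus\partial Q$. By quasiconvexity, there are rays from $x$
and $y$ which avoid $Q$ and end outside $\partial Q$. Thus $\partial Q$
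separates $\partial G$.

Let $U$ be a component of $\partial G\setminus\partial Q$, let $V$ be a
component of the complement of the closure of $U$, and let
$T\subseteq\partial Q$ be the frontier of $V$. Then $T$ separates $U$ from $V$,
so it has at least two points, and it lies in the closure of both sets. If
$\xi\in T$ and $\rho\ll\operatorname{diam}T$, both $U$ and $V$ meet the annulus
of radius $\rho$ about $\xi$. Hence $T$ meets the enlarged annulus. So $T$ is
uniformly perfect, with a constant depending only on $G$, contrary to
Proposition~\ref{prop:clusters}(3).
\end{proof}

\begin{lemma}\label{lem:independent}
Let $G$ be rigid and let $L$ be large. Let $Q_0,\dots,Q_n$ be $r$-quasiconvex
sets at mutual distance greater than $L$, and let $\omega_i$ be a finitely
supported $2$-cocycle on the simplices meeting $Q_i$. If $\sum_i[\omega_i]=0$,
then $[\omega_0]=0$.
\end{lemma}

\begin{proof}
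Take a base point $o\in Q_0$, and let $q_i\in Q_i$ be nearest to $o$. We may
assume that $n\ge1$ and that $a=d(o,q_n)$ is the largest of these distances.
By induction it is enough to show that $[\omega_n]=0$.

Choose a ray from $o$ passing within $O(1)$ of $q_n$, with endpoint $\xi$.
Points $y\in Q_n$ satisfy $(y|\xi)\ge a-O(1)$. Points $y\in Q_i$, $i<n$,
satisfy $(y|\xi)\le a-L/3$. Indeed, $[o,y]$ passes near $q_i$ and then stays
near $Q_i$, so otherwise $Q_i$ would come within $2L/3+O(1)$ of $q_n$.

By (B1), the class $[\omega_n]=-\sum_{i<n}[\omega_i]$ vanishes on each of the
sets
\[
 \{\zeta:(\zeta|\xi)\le a-L/8\},\qquad\{\zeta:(\zeta|\xi)\ge a-L/4\}.
\]
By Mayer--Vietoris, it comes from a locally constant function on their
intersection, an annulus whose ratio of radii grows with $L$. By annular linear
connectivity, this function is constant on a middle annulus. Shrinking the two
sets so that they meet only there, we obtain $[\omega_n]=0$.
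\end{proof}

\section{Free-by-cyclic groups}

From now until Section~\ref{sec:applications}, $\Gamma$ is a torsion-free,
non-elementary, locally quasiconvex hyperbolic group which is free-by-cyclic.
By Feighn and Handel \cite{FeighnHandel}, every nontrivial finitely generated
subgroup $\Lambda\le\Gamma$ has a presentation
\begin{equation}\label{eq:FH}
 \Lambda=\langle F,t\mid t^{-1}at=\psi(a),\ a\in F_0\rangle,
\end{equation}
where $F$ is free of finite rank, $F_0$ is a free factor, and
$\psi:F_0\to F$ is injective.

A point of $\partial\Gamma$ lies in the limit sets of boundedly many cosets of
a given quasiconvex subgroup, since a ray to it eventually stays near all of
them. So $F_0\ne F$ unless $\Lambda$ is cyclic, and
\begin{equation}\label{eq:betti}
 \bone(\Lambda)\ge-\chi(\Lambda)=\rk F-\rk F_0>0
 \qquad\text{for noncyclic }\Lambda.
\end{equation}

Fix a presentation \eqref{eq:FH} of $\Gamma$ itself, using a basis of $F$ that
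extends a basis of $F_0$. The kernel of $\Gamma\to\mathbb Z/n$, $t\mapsto1$,
$F\mapsto0$, is generated by $n(\rk F-\rk F_0)+O(1)$ elements. The index
formula for cost \cite{GaboriauCost} therefore gives
\begin{equation}\label{eq:mincost}
 \cost(\Gamma)=1+\bone(\Gamma).
\end{equation}

Let $K$ be the Cayley $2$-complex, which is contractible. The boundary of a
cell is an embedded polygon. It consists of a \emph{bottom} edge labelled by a
generator $a$ of $F_0$, two $t$-edges, and a \emph{top} path labelled
$\psi(a)$. Put
\[
 M=H^2_c(K)=\cH^1(\partial\Gamma).
\]
This space is spanned by the classes $[D]$ of the cells, and its dual is the
space of locally finite $2$-cycles. Since $\dim\partial\Gamma\le1$
\cite{BestvinaMess}, the restriction $M\to\cH^1(T)$ is onto for every closed
$T\subseteq\partial\Gamma$.

The \emph{energy} of a function $f$ on the vertices of a graph is $\|df\|_2^2$.
For a complex function $u$ on the vertices of a $2$-complex, let $w(u,p)$ be
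the $2$-cochain whose value on a cell is the winding number about
$p\in\mathbb C$ of the polygon traced by $u$ along its boundary.

\begin{proposition}\label{prop:vortex}
For every cell $D$ there is $u:\Gamma\to\mathbb C$ of finite energy such that
the segments traced by $u$ along edges avoid a disc about $0$, and $w(u,0)$ is
a finitely supported cocycle representing $[D]$. Consequently, every finitely
supported $2$-cochain on $K$ is the coboundary of a square-summable
$1$-cochain.
\end{proposition}

\begin{proof}
Let $\calA$ be the algebra of finite-energy functions that extend continuously
to $\Gamma\cup\partial\Gamma$. It suffices to show that $\calA$ separates the
points of $\partial\Gamma$. Indeed, Stone--Weierstrass then lets us approximate
a map $\partial\Gamma\to S^1$ representing $[D]$ by some
$u\in\calA\otimes\mathbb C$. After a perturbation at finitely many vertices,
$u$ is as required, and its angle increments divided by $2\pi$ form a
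square-summable primitive of $w(u,0)$.

Following \cite{BourdonKleiner}, call two boundary points equivalent if $\calA$
does not separate them. Suppose that a class $\Xi$ has more than one point.
By compactness, given any neighbourhood of $\Xi$ in $\Gamma\cup\partial\Gamma$,
some $f\in\calA$ is supported there and equals $1$ on $\Xi$. If $\Xi$ were
disconnected, restricting such an $f$ to one part of a disconnected
neighbourhood would separate points of $\Xi$. Thus $\Xi$ is a continuum. We
translate it so that $e\in\hull(\Xi)$.

\emph{Step 1: flows.} Let $P$ be a path or a boundary continuum, two of whose
points are joined by a geodesic that passes near a vertex $x$ and ends far from
it on both sides. We claim that there is a unit flow $\gamma$ from $x$ to a
probability measure on $P$ such that, with uniform constants,
\begin{equation}\label{eq:flow}
 \sum_{d(x,a)\ge k}\gamma(a)^2\le Ce^{-\epsilon k}\qquad(k\ge0).
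\end{equation}
Give the Cayley graph the length density $e^{-\epsilon d(x,\cdot)}$, with
$\epsilon$ small. In the completion, $P$ has diameter bounded below \cite{BHK}.
The distance from a suitable point of $P$ takes on $P$ all values in an
interval of definite length. Lifting Lebesgue measure, we get a probability
measure on $P$ which gives mass $O(\rho)$ to sets of diameter $\rho$. Average
geodesics from $x$ against it. An edge at distance $k$ is used with probability
$O(e^{-\epsilon k})$, and these probabilities sum to at most one for each $k$.
This proves \eqref{eq:flow}.

\emph{Step 2: $\calA$ is dense.} Let $\calH$ be the Hilbert space of
differentials of finite-energy functions. Let $b(g)\in\calH$ be the projection
of a path $p_g$ from $e$ to $g$, so that $\langle b(g),df\rangle=f(g)-f(e)$.
These vectors span a dense subspace. Write $b(g)=df_g$, and call $f_g$ a
\emph{voltage}.

A voltage minimizes energy given its values at $e$ and $g$. It is therefore
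bounded, and each component of $\{f_g>c\}$ or $\{f_g<c\}$ contains $e$ or $g$.
Suppose that $\{f_g>c\}$ accumulates at $\xi\in\partial\Gamma$. Apply Step~1 to
paths in this set from points near $\xi$ to $\{e,g\}$. As $x\to\xi$ along a
ray, \eqref{eq:flow} gives $\langle\gamma,df_g\rangle\to0$, and hence
$\liminf f_g(x)\ge c$. The same argument applies to sublevel sets. Thus $f_g$
has a limit at every $\xi$, and $f_g\in\calA$.

\emph{Step 3: small displacements.} The group acts on $\calH$ by the affine
isometries $g\cdot v=gv+b(g)$. For $x\in\hull(\Xi)$, let $\gamma_x$ be the flow
from $x$ to $\Xi$, and let $v$ be the projection of $\gamma_e$ to $\calH$. Then
$\langle v,df\rangle=f(\Xi)-f(e)$ for $f\in\calA$. By Step~2, $v$ and $\Xi$
have the same stabilizer $\Lambda$, and $x^{-1}\cdot v$ is the projection of
$x^{-1}\gamma_x$. By \eqref{eq:flow}, these vectors form a precompact set. So
for every $\kappa>0$, finitely many right translates of
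\[
 S_\kappa=\{g:\|g\cdot v-v\|<\kappa\}
\]
cover $\hull(\Xi)$. In particular, $S_\kappa$ is infinite and is not contained
in a cyclic subgroup.

We claim that, for small $\kappa$, any two noncommuting $g,h\in S_\kappa$ have
a common fixed point. Consider
\[
 T:\ell^2(\Gamma)^2\to\calH,\qquad T(\alpha,\beta)=\alpha\,b(g)+\beta\,b(h),
\]
and the map $T_0(\alpha,\beta)=\alpha(g-1)+\beta(h-1)$. The latter is onto
$\ell^2(\Gamma)$, since $\langle g,h\rangle$ is nonamenable. Its kernel $V$ has
von Neumann dimension one and contains $\ker T$. We have
$\|b(g)\|,\|b(h)\|\le2\|v\|+\kappa$, and on $V$
\[
 T(\alpha,\beta)=\alpha(g\cdot v-v)+\beta(h\cdot v-v).
\]
Thus the tracial $2$-norms satisfy $\|T\|_2\le C$ and
$\|T|_V\|_2\le\sqrt2\,\kappa$.

The map $(z,\alpha,\beta)\mapsto\partial z+\alpha p_g+\beta p_h$, with $z$ a
$2$-chain, is a matrix over $\mathbb Z\Gamma$. It is block triangular with
diagonal blocks $\partial$ and $T$. Since $\Gamma$ is sofic, its
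Fuglede--Kadison determinant is at least one \cite{ElekSzabo}. On a module of
dimension one, the determinant of an injective map is at most its $2$-norm. So
if $T$ were injective, \cite[Theorem~3.14]{Lueck} would give
\[
 1\le\det(\partial)\det(T)\le\det(\partial)\cdot\sqrt2\,\kappa\cdot C,
\]
which fails for small $\kappa$. By Linnell's theorem \cite{Linnell}, kernels of
matrices over $\mathbb Z\Gamma$ have integral dimension. Therefore $\ker T=V$
and $T$ factors through $T_0$. That is, $b(g)=(g-1)v'$ and $b(h)=(h-1)v'$ for
some $v'\in\calH$, and $-v'$ is a common fixed point.

A nontrivial element has at most one fixed point, and commuting is an
equivalence relation on $\Gamma\setminus\{e\}$. Hence all of $S_\kappa$ fixes
one point $v_0$, the same for all small $\kappa$. As $g\to\infty$ in
$S_\kappa$, we have $\|g\cdot v-v\|\to\sqrt2\,\|v-v_0\|$, so $v=v_0$. Thus
$S_\kappa\subseteq\Lambda$, and $\Lambda$ acts cocompactly on $\hull(\Xi)$.
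It is quasiconvex with limit set $\Xi$.

\emph{Step 4: $\bone(\Lambda)=0$.} Functions in $\calA$ are constant on
$\partial\Lambda$. So by Step~2, restriction from $\Gamma$ to $\Lambda$ is zero
on first reduced $\ell^2$-cohomology. We show that it is also onto.

The action of $\Lambda$ on $(\Gamma\cup\partial\Gamma)\setminus\Xi$ is proper
and cocompact. Since $\Xi$ is a class, there is a nonnegative function in
$\calA$ that vanishes near $\Xi$ and is positive on a compact set meeting all
orbits. Normalizing its translates gives a partition of unity
$(\lambda\varphi)_{\lambda\in\Lambda}$ on $\Gamma$. Here $\varphi$ has finite
energy, and its support is adjacent to only finitely many of its translates.
If $f$ has finite energy on $\Lambda$, then
$\sum_\lambda f(\lambda)\,\lambda\varphi$ has finite energy on $\Gamma$, and on
$\Lambda$ it differs from $f$ by an $\ell^2$ function. Hence $\bone(\Lambda)=0$,
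contradicting \eqref{eq:betti}.
\end{proof}

\section{A path of random complexes}

A \emph{graph over $K$} is a graph $Y$ with a label-preserving map $\pi$ to the
Cayley graph. We require finite fibres, no isolated vertices and no repeated
edges, and we number the vertices of each fibre. We attach a $2$-cell to every
closed lift of the boundary of a cell of $K$. A class $[\omega]\in M$
\emph{dies} on $Y$ if $\pi^*\omega=d\eta$ for some finitely supported
$1$-cochain $\eta$ on $Y$.

The \emph{size} $|Y|$ of an invariant random graph over $K$ is the expected
number of edges starting over $e$. The laws of size at most $N$ form a compact
metrizable space under local weak convergence. If $|Y|<\infty$, then the
pullback of any fixed square-summable cochain is almost surely square-summable.

\begin{definition}[Excess]
Let $|Y|<\infty$. Let $\calZ(Y)$ be the space of closed square-summable
$1$-cochains on $Y$. Let $\calE(Y)\subseteq\calZ(Y)$ be the closed span of the
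differentials of finitely supported functions and of pullbacks of voltages.
The \emph{excess} of $Y$ is
\[
 \ex(Y)=\dim\calZ(Y)-\dim\calE(Y),
\]
where $\dim$ is the expected trace of the orthogonal projection over the edges
starting over $e$. We call $Y$ \emph{neutral} if $\ex(Y)=0$.
\end{definition}

When the fibres are bounded, $\ex(Y)$ is the dimension of the cokernel of
$\pi^*:H^1(K)\to H^1(Y)$. Here $H^1$ is taken with coefficients in the
affiliated operators of the crossed product, where dimension is additive
\cite[Chapter~8]{Lueck}. In particular, $\ex(Y')\le\ex(Y)$ if there is a map
$Y\to Y'$ over $K$ that is injective on $H^1$, or if $Y'\subseteq Y$ and
restriction is onto on $H^1$.

\subsection{Folding and collapsing}

A \emph{round} consists of the following three local operations.
\begin{enumerate}
\item Simultaneously identify all pairs of edges that share a vertex and have
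the same image in $K$.
\item Call an edge \emph{free} if it lies in exactly one cell. From every cell
having a free edge, delete the first one.
\item Delete all edges that lie in no cell.
\end{enumerate}
Folding is injective on $H^1$, because a primitive of a pulled-back cochain
agrees at identified vertices. After a deletion, a cochain extends over each
deleted free edge so as to have any prescribed coboundary on its cell. So a
round increases neither size nor excess, and a class that dies after the round
already died before it.

\begin{lemma}\label{lem:round}
There are $N,c>0$ such that, if $Y$ has bounded fibres, $\ex(Y)\le1$ and
$|Y|\ge N$, then a round reduces its size to at most $(1-c)|Y|$.
\end{lemma}

\begin{proof}
Otherwise there are $Y_n$ with $\ex(Y_n)\le1$ and $|Y_n|\to\infty$ that lose
only $o(|Y_n|)$ edges in a round. At a vertex where $\pi$ is not locally
injective, the degree is at most a constant times the number of edges lost by
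folding there. So only $o(|Y_n|)$ edges meet such vertices. Root $Y_n$ at a
random edge and pass to a local limit $W$. This is a unimodular complex of
bounded degree which immerses in $K$, and each of its edges lies in at least
two cells.

We have $\dim\calZ(Y_n)\le(\text{density of vertices})+\bone(\Gamma)+1$. On the
other hand, each cell imposes at most one condition on cochains supported away
from the exceptional vertices. Dividing by $|Y_n|$, we see that the mean Euler
characteristic of $W$ is nonnegative.

Let $Z$ be the graph obtained from $W$ by removing the cells and the $t$-edges.
It is a forest, since it immerses in the trees of $F$. Let $X\subseteq Z$ be
the union of the bottom edges. The cells correspond bijectively to the edges of
$X$, and the $t$-edges to the vertices of $X$. Every $t$-edge lies in at least
two cells, so $X$ has no leaves. Since $\psi$ is injective and every edge lies
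in a cell, all components of $Z$ are infinite. The inequality for the Euler
characteristic says that, on average,
\begin{equation}\label{eq:euler}
 \#\{\text{edges of }Z\text{ outside }X\}\le\#\{\text{vertices of }Z\text{ outside }X\}.
\end{equation}

Components of $Z$ disjoint from $X$ satisfy the reverse inequality, being
infinite unimodular trees. In the other components, let each vertex outside $X$
divide a unit mass among its edges leading closer to $X$. Each edge receives at
most one unit, so by \eqref{eq:euler} every edge outside $X$ receives exactly
one. It follows that a component of $Z$ contains at most one component $C$ of
$X$. By mass transport, the trees hanging off $C$ are finite. Thus $C$ carries
all the ends of its component in $Z$.

An edge of $C$ is the bottom of only one cell, so it also lies in the top of a
cell. Let $C'$ be the component of $X$ containing the bottom of that cell. The
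tops of the cells over $C'$ lie in the same component of $Z$ as $C$, and so
every ray in $C'$ is asymptotic in $K$ to a ray in $C$. Iterating, we find
points of $\partial\Gamma$ in the limit sets of arbitrarily many cosets of
$F_0$. These cosets are distinct, as their $t$-exponent sums differ. This
contradicts the quasiconvexity of $F_0$.
\end{proof}

\begin{proposition}\label{prop:path}
Suppose that the Bernoulli shift has cost $1+\bone(\Gamma)$. For every
$\varepsilon\in(0,1)$ there is a weakly continuous path $(Y_s)_{s\in[0,1]}$ of
factor of iid graphs over $K$, with bounded fibres, such that
\[
 |Y_s|\le N,\qquad\ex(Y_s)\le\varepsilon,\qquad Y_0=\varnothing,
\]
and almost surely no nonzero class dies on $Y_1$.
\end{proposition}

\begin{proof}
Take a generating graphing of cost less than $1+\bone(\Gamma)+\varepsilon/2$.
Keep finitely many of its pieces, each given by a group element, and add a
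small set of Cayley edges. We obtain a graphing of cost less than
$1+\bone(\Gamma)+\varepsilon$ in which the endpoints of each Cayley edge $a$
are joined by a path $\tau_a$ of bounded length. Subdivide its edges to get a
graph $\Phi$ over $K$.

Regarded as a complex without cells, $\Phi$ has
$\dim H^1(\Phi)<\bone(\Gamma)+\varepsilon$. The paths $\tau_a$ show that
$H^1(K)\to H^1(\Phi)$ is injective, so its cokernel has dimension less than
$\varepsilon$. Cochains on a subgraph extend to $\Phi$, so every invariant
subgraph has excess less than $\varepsilon$.

First add the edges of the graphing at independent uniform times. This gives a
path from $\varnothing$ to $\Phi$. Then, again at independent uniform times,
add each Cayley edge $a$ by gluing along $\tau_a$ a van Kampen diagram of
bounded size for the loop $a\tau_a^{-1}$. The diagrams are simply connected and
are glued along connected paths, so restriction to $\Phi$ is injective on
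$H^1$. The excess therefore stays below $\varepsilon$. The final graph contains
a copy of $K$, so no nonzero class dies on it.

The sizes along this path are bounded. Apply the same large number of rounds to
every graph on it. Rounds are local, so the path remains continuous, and
Lemma~\ref{lem:round} gives the bound $N$.
\end{proof}

\subsection{Neutral limits}

\begin{lemma}\label{lem:limit}
Let $Y_n$ be factor of iid graphs with bounded fibres, $|Y_n|\le N$ and
$\ex(Y_n)\to0$. Then every weak limit $Y$ is neutral.
\end{lemma}

\begin{proof}
Call $x\in\Gamma$ \emph{heavy} if more than $k$ edges meet its fibre, and let
$Y^k$ be obtained by deleting the heavy fibres. A closed cochain on $Y_n^k$
extends by zero to $Y_n$ if it vanishes within a fixed distance of the heavy
points. Hence $\ex(Y_n^k)\le\ex(Y_n)+\delta_{n,k}$, where $\delta_{n,k}$ is the
density of the edges of $Y_n^k$ near heavy points. Since $|Y|\le N$, dominated
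convergence gives $\lim_k\lim_n\delta_{n,k}=0$.

By Proposition~\ref{prop:vortex}, $\partial$ is injective on square-summable
$2$-chains of $K$. So $\ex(Y_n^k)$ is the dimension of the kernel of
\[
 (\alpha,z)\longmapsto(d\alpha,\ \partial\alpha,\ \pi_*\alpha-\partial z),
\]
where $\alpha$ is a $1$-chain on $Y_n^k$ and $z$ is a $2$-chain on $K$. For
fixed $k$, this is an integer matrix whose entries are bounded local functions
of $Y_n$. Its spectral measures thus converge weakly. Bernoulli shifts of sofic
groups satisfy the determinant conjecture \cite{ElekLippner}, so these measures
give $(0,\lambda]$ mass at most $C_k/|\log\lambda|$. As in L\"uck's
approximation theorem, it follows that $\ex(Y_n^k)\to\ex(Y^k)$.

Finally, restriction maps $\calZ(Y)$ into $\calZ(Y^k)$, and maps $\calE(Y)$
onto a dense subspace of $\calE(Y^k)$. Therefore
$\ex(Y)\le\ex(Y^k)+|Y|-|Y^k|\to0$.
\end{proof}

\begin{lemma}\label{lem:split}
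If $Y$ is neutral, then almost surely the following hold.
\begin{enumerate}
\item Suppose that $\pi^*\omega=d\eta$, with $\omega$ and $\eta$ finitely
supported. Then for every finite $1$-cycle $z$ of $Y$, the value of $\omega$ on
the filling of $\pi_*z$ is $\eta(z)$.
\item For every $\omega\in M$ and every component $C$ of $Y$, there is
$\omega_C\in M$ with $\pi^*\omega_C=\one_C\,\pi^*\omega$ in $H_c^2(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use Proposition~\ref{prop:vortex} to write $\omega=d\alpha$, where
$\alpha$ is a combination of fixed square-summable primitives of cells. Then
$\pi^*\alpha-\eta$ lies in $\calZ(Y)=\calE(Y)$, so it vanishes on finite
cycles.

For (2), we may take $\omega=[w(u,0)]$ as in Proposition~\ref{prop:vortex}.
Let $\Delta$ be a small closed disc about $0$ avoided by the segments of $u$.
Put $v=u\circ\pi$ on $C$ and $v=1$ elsewhere. Then
\[
 w(v,p)=\one_C\,\pi^*w(u,0)\qquad(p\in\Delta).
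\]
By neutrality, $v$ is approximated in energy by functions
$v'=u'\circ\pi+\varphi$, with $u'$ of finite energy and $\varphi$ finitely
supported. Adding constants to $u'$, we arrange that $v'\to v$ pointwise on $C$.

Choose a finite set $E$ of edges of $C$ carrying all but $\kappa$ of the energy
of $v$. On the finitely many cells containing an edge of $E$, we eventually
have $w(v',p)=w(v,p)$ for all $p\in\Delta$. The polygon of any other cell lies
in a disc centred on its longest side, with radius a bounded multiple of the
length of that side. For good approximations, the discs of $v$ and of $v'$ have
total area $O(\kappa)$. So if $\kappa$ is small, then $w(v',p)=w(v,p)$ on all
cells for a set of $p\in\Delta$ of positive area.

The same area bound on $K$, with Borel--Cantelli, shows that $w(u',p)$ is
finitely supported for almost every $p$. Its pullback differs from $w(v',p)$ by
the coboundary of a finitely supported cochain, namely the difference of the
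angle increments divided by $2\pi$. Take $\omega_C=[w(u',p)]$.
\end{proof}

\section{Proof of the criterion}

Fix a finitely generated rigid subgroup $H\le\Gamma$, so that
$\partial H\subseteq\partial\Gamma$. Call a class in $M$ \emph{visible} if its
restriction to $\partial H$ is nonzero. Being a Peano continuum without cut
points, $\partial H$ contains circles, and so visible classes exist. A
\emph{distinguished component} of a random graph $Y$ over $K$ is a measurable
$H$-equivariant choice of a component of $Y$.

\subsection{A dichotomy}

In the next two lemmas, $Y$ is a neutral weak factor of iid.

\begin{lemma}\label{lem:circles}
If almost surely no visible class dies on $Y$, then $Y$ has a distinguished
component.
\end{lemma}

\begin{proof}
An oriented circle $c\subseteq\partial H$ defines a nonzero functional on $M$,
which we also denote by $c$. It vanishes on the classes that die. For each
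component $C$ of $Y$, the formula
\[
 c_C(\omega)=c(\omega_C)
\]
therefore defines a functional on $M$, that is, a locally finite $2$-cycle. The
class $\omega-\sum_C\omega_C$ dies, where the sum is over the finitely many
components meeting the support of $\pi^*\omega$. Hence $c=\sum_Cc_C$.

We claim that $c_C$ is a multiple of $c$. For a cell $D$, let $\rho(D)<\infty$
be the least radius such that all the classes $[D]_C$ can be chosen with
support within $\rho(D)$ of $D$. Let $B\subseteq\Gamma$ consist of the vertices
of the cells with $\rho(D)>R$. For large $R$, Proposition~\ref{prop:clusters}
applies to $B$, and its clusters have totally disconnected limit sets.

By (B1), the cells with $\rho(D)\le R$ in the support of $c_C$ lie in a bounded
neighbourhood $W$ of $\hull(c)$. Every other cell of the support lies in a
cluster. Let $W'$ be the union of $W$ and the clusters $Q_i$ that meet it. Then
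$c_C$ is the sum of a cycle on $W'$ and of cycles on the remaining clusters.
The latter vanish by (B2).

The limit set of $W'$ is $T=c\cup\bigcup_i\partial Q_i$. To see this, suppose
that points $x_j$ of distinct clusters converge to $\xi$, and choose points
$y_j\in W$ in the same clusters. We may assume that $y_j\to\xi'\in c$. If
$\xi\ne\xi'$, quasiconvexity would force infinitely many clusters to meet one
ball. Now $T\setminus c$ is zero-dimensional by the countable sum theorem, so
$\cH^1(T)\to\cH^1(c)$ is injective. By (B2), $c_C$ vanishes on the kernel of
$c$. Thus $c_C=\lambda_Cc$, as claimed.

Since $(\omega_C)_C-\omega_C$ dies, we have $\lambda_C^2=\lambda_C$. Also
$\sum_C\lambda_C=1$. So exactly one component $C(c)$ has $\lambda_C=1$.

It remains to show that $C(c)$ does not depend on $c$, since it is then
$H$-equivariant. Suppose that $c$ and $c'$ meet in a nondegenerate arc. They
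are independent functionals and, with suitable orientations, the third circle
in their union is $c-c'$. By linearity $C(c)=C(c')$. Two disjoint circles in
$\partial H$ are joined by two disjoint arcs \cite{Whyburn}, so some circle
meets each of them in an arc. Finally, any two circles are disjoint from a
third. Indeed, their union is not all of $\partial H$, which has no local cut
points, and $H$ moves a circle into any nonempty open set.
\end{proof}

Suppose now that $Y$ has a distinguished component. For $h\in H$, choose
equivariantly a vertex $\sigma_h$ of this component. For every edge $(h,h')$ of
the Rips complex of $H$, choose equivariantly a path in $Y$ from $\sigma_h$ to
$\sigma_{h'}$. Let $B_k\subseteq H$ be the set of those $h$ for which
$d(h,\pi\sigma_h)>k$ or one of the paths at $h$ is longer than $k$. Then
$\dens B_k\to0$.

\begin{lemma}\label{lem:survive}
If $Y$ has a distinguished component, then almost surely no visible class dies
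on $Y$.
\end{lemma}

\begin{proof}
Let $\iota$ be an equivariant chain map from the Rips complex of $H$ to $K$
extending the inclusion. On $H^2_c$ it induces restriction to $\partial H$.
Suppose that the lemma fails. Then there is a ball $Q_0\subseteq H$ such that,
with positive probability, $\pi^*\omega=d\eta$ for some finitely supported
$\omega,\eta$, with $[\omega]$ visible and $\iota^*\omega$ supported in $Q_0$.
Take $L$ as in Lemma~\ref{lem:independent}. By
Proposition~\ref{prop:clusters}, for large $k$ we have
$d(Q_0,\overline{B_k})>L$ on a part of this event of positive probability.

For an edge $a=(h,h')$ missing $B_k$, let $\tau$ be its path in $Y$. Close up
$\iota(a)-\pi_*\tau$ using fixed geodesics from $h$ and $h'$ to $\pi\sigma_h$
and $\pi\sigma_{h'}$. Define $\eta'(a)$ to be $\eta(\tau)$ plus the value of
$\omega$ on the filling of this loop, and put $\eta'=0$ on all other edges.
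The loops have bounded length, so $\eta'$ is finitely supported. By
Lemma~\ref{lem:split}(1), $\iota^*\omega=d\eta'$ on every triangle missing
$B_k$. Thus $\iota^*\omega-d\eta'$ is a finite sum of cocycles, each supported
on the simplices meeting one cluster. Lemma~\ref{lem:independent} gives
$[\iota^*\omega]=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:gap}
The Bernoulli shift of $\Gamma$ has cost greater than $1+\bone(\Gamma)$.
\end{proposition}

\begin{proof}
Suppose not, and take the paths of Proposition~\ref{prop:path} with
$\varepsilon\to0$. Along a subsequence, their images converge in the Hausdorff
metric to a compact connected set $\calK$ of laws. Every law in $\calK$ is a
weak factor of iid, and it is neutral by Lemma~\ref{lem:limit}.

Let $\calL$ be the set of laws under which some visible class dies with
positive probability. Once the supports of $\omega$ and $\eta$ are confined to
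a given ball, this is a local event. Hence $\calL$ is open. It contains the law
of the empty graph, and none of the laws of the endpoints $Y_1$. So both
$\calK\cap\calL$ and $\calK\setminus\calL$ are nonempty.

We show that $\calK\setminus\calL$ is also open in $\calK$. By
Lemma~\ref{lem:circles}, a law $\mu$ in this set has a distinguished component.
Approximate $\sigma_e$ in probability by a partially defined local function
$\sigma'_e$ of $Y$, and translate it to define $\sigma'_h$ for $h\in H$. Let
$B$ be the set of $h$ for which $\sigma'_h$ is undefined, or is not joined to
$\sigma'_{h'}$ by a path of length at most $k$ for some neighbour $h'$. With a
good approximation and large $k$, the density of $B$ under $\mu$ is less than
the constant $\eta_0$ of Lemma~\ref{lem:giant}.

The event $e\in B$ is local, so the same bound holds for all $\mu'\in\calK$
near $\mu$. Under $\mu'$, Lemma~\ref{lem:giant} selects a component of
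$H\setminus B$, and $\sigma'$ maps it into a single component of $Y$. By
Lemma~\ref{lem:survive}, $\mu'\notin\calL$. This contradicts the connectedness
of $\calK$.
\end{proof}

\subsection{Applications}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Choose a torsion-free free-by-cyclic subgroup $\Gamma'$ of finite index $n$.
It still contains a rigid subgroup. Both $\cost-1$ and $\bone$ are multiplied
by $n$ on passing to $\Gamma'$, so \eqref{eq:mincost} gives
$\cost(\Gamma)=1+\bone(\Gamma)$. The Bernoulli shift $\Omega$ of $\Gamma$
restricts to a Bernoulli shift of $\Gamma'$. By Proposition~\ref{prop:gap}, the
compression formula \cite[Proposition~II.6]{GaboriauCost}, and the fact that
graphings lift to extensions,
\[
\begin{aligned}
 n\,\bone(\Gamma)<\cost(\Gamma'\curvearrowright\Omega)-1
 &=n\bigl(\cost(\Gamma\curvearrowright\Omega\times\Gamma/\Gamma')-1\bigr)\\
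 &\le n\bigl(\cost(\Gamma\curvearrowright\Omega)-1\bigr).
\end{aligned}
\]
This is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Theorem~\ref{thm:criterion} gives (1)$\Rightarrow$(2). By Bowditch
\cite{Bowditch} and Louder--Touikan \cite{LouderTouikan}, $\Gamma$ has a finite
hierarchy over trivial and cyclic subgroups whose terminal groups are free,
surface groups, or rigid; see the proof of
\cite[Corollary~1.2]{CarrascoMackay}. Free groups and surface groups satisfy
(3), so (2)$\Rightarrow$(3). The implication (3)$\Rightarrow$(4) is
\cite[Theorem~1.1]{CarrascoMackay}. Rigid groups have conformal dimension
greater than one \cite{Mackay}, which gives (4)$\Rightarrow$(2).

Assume (3). Gaboriau's formulas for splittings over amenable subgroups
\cite{GaboriauCost} show inductively that every free action has cost at most
$1-\chi(\Gamma)$. Since $\Gamma$ has a two-dimensional classifying space, this
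is at most $1+\bone(\Gamma)$. Hence (1) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
Cubulated locally quasiconvex hyperbolic groups are virtually free-by-cyclic by
Linton's appendix to \cite{FisherSanchez}. One-relator groups of primitivity
rank different from two are locally quasiconvex hyperbolic \cite{Linton} and
virtually free-by-cyclic \cite{KielakLinton}. If $\Cdim\partial\Gamma>1$, then
Theorem~\ref{thm:classification} provides a rigid subgroup inside a
torsion-free subgroup of finite index, and Theorem~\ref{thm:criterion} applies.
The converse is part of Theorem~\ref{thm:classification}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
With probability tending to one, $w$ has primitivity rank $m$ \cite{Kapovich},
and the boundary of the group is a Menger curve \cite{Champetier}. The group is
then torsion-free and rigid, and has cost $m-1$ by \cite{PoulinWrobel}. As in
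the preceding proof, Theorem~\ref{thm:criterion} applies.
\end{proof}

\end{document}
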